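# The 7/2 law for turbulence without pressure in $d$ dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the steady state of the inviscid Burgers equation on the $d$-dimensional torus, driven by a smooth Gaussian potential force that is white in time. Without any closure or assumption on the shocks, we prove that the probability density functions of the longitudinal velocity derivative, of the divergence, and of the lowest eigenvalue of the velocity gradient behave as $C|z|^{-7/2}$ for $z\to-\infty$, with $0<C<\infty$, in every dimension. For $d=1$ this is the law predicted by E, Khanin, Mazel and Sinai. Large gradients are asymptotically of rank one, and no constant dissipative anomaly can close the equation for their distribution.

## I. Introduction

The left tail of the velocity-gradient probability density function (PDF) has long been used to test theories of forced Burgers turbulence. A. Polyakov [1] treated the dissipative term by an operator product expansion. S. Boldyrev [2] carried this approach to $d$ dimensions, replacing the dissipative term by a constant multiple of the PDF. He obtained a closed equation and, from it, the exponent $(d+1)(d+2)/2$ for the left tail of longitudinal velocity differences. Another multidimensional calculation gave $5/2$ for all $d$ [3].

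For $d=1$, W. E, K. Khanin, A. Mazel and Ya. Sinai [4] attributed the tail to nascent shocks and predicted the exponent $7/2$. W. E and E. Vanden Eijnden [5] obtained this value from master equations, under working assumptions on the shocks. J. Bec [6] confirmed it numerically and derived a formal expression for the prefactor. As he explains, these derivations require that shock births do not cluster. For $d>1$, U. Frisch, J. Bec and B. Villone [7] found the same exponent for the mass density of the *unforced* problem, using a quartic normal form. We know of no proof for the forced steady state, even for $d=1$.

In the present paper we give a proof for all $d$. The local mechanism is that of [4,7], which also appears in the theory of soft modes at a random global minimum [8]. The new part is the control of the infinite past, which shows that no other configurations contribute and that the prefactor is finite. For this we use a one-parameter averaging of Wegner's type [9]. We also use the idea of K. Khanin and K. Zhang [10], developed for kick forcing, that nondegeneracy of a minimum leads to hyperbolicity and smoothness. The estimates we need are proved below.

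The equation is

$$\mathbf u_t+(\mathbf u\cdot\nabla)\mathbf u=\nu\Delta\mathbf u+\nabla\dot F,\qquad \mathbf u=\nabla\psi,\qquad x\in\mathbb R^d/2\pi\mathbb Z^d,\tag{1}$$

with the potential

$$F(x,t)=\sum_k\sigma_k\,[B_k(t)\cos k\cdot x+B_k'(t)\sin k\cdot x].\tag{2}$$

The sum contains one vector from each pair $\pm k\ne0$ in $\mathbb Z^d$. The $B_k,B'_k$ are independent Brownian motions, and $\sigma_k$ decays faster than any power. We assume that the largest scales are forced: if $k_1,\dots,k_d$ is the standard basis, then

$$\sigma_k>0\quad\text{for }k=k_i\text{ and }k=k_i+k_l,\qquad1\le i\le l\le d.\tag{3}$$

We work at $\nu=0$, where for $r<t$

$$\psi(x,t)=\min_{\gamma(t)=x}\Big\{\psi(\gamma(r),r)+\int_r^t\tfrac12|\dot\gamma|^2dt'+\int_r^tF(\gamma,dt')\Big\}.\tag{4}$$

For $H^1$ paths the last integral is defined as $W(\gamma(t),t)-\int_r^t\nabla W(\gamma,t')\cdot\dot\gamma\,dt'$, with $W=F-F(\cdot,r)$.

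A *steady state* is a solution for all times such that $\psi-b\cdot x$ is periodic for a fixed $b$, the law of $\mathbf u(\cdot,t)$ does not depend on $t$, and $\mathbf u(\cdot,t)$ is independent of the later increments of $F$. For their construction and their relation to the limit $\nu\to0$, see [11–13]. Our result holds for any such state.

## II. Velocity-gradient PDF

The function $\psi(\cdot,t)$ is semiconcave. By Alexandrov's theorem, at almost every point it has a second-order Taylor expansion, and its supergradient is differentiable there. Let $A=\nabla^2\psi(x,1)$ at a uniformly distributed point $x$. This is the velocity gradient away from the shocks. Let $\lambda_1\le\dots\le\lambda_d$ be its eigenvalues, and let $\pm e$ be a unit eigenvector for $\lambda_1$.

**Theorem.** *Assume (3). There is a finite measure $m$ of full support on the directions $\pm e$ with the following properties.*

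*(a) For every symmetric matrix $\Pi\ge0$ of trace one, $\operatorname{Tr}\Pi A$ has a density $p_\Pi$ with*

$$\lim_{s\to\infty}s^{7/2}p_\Pi(-s)=\int(e\cdot\Pi e)^{5/2}\,m(de)\in(0,\infty).\tag{5}$$

*(b) The eigenvalue $\lambda_1$ has a density $p$ with $s^{7/2}p(-s)\to\int m(de)$. Conditionally on $\lambda_1=-s$, the vector $(\pm e,\lambda_2,\dots,\lambda_d)$ converges in law as $s\to\infty$. The limiting law of $\pm e$ is proportional to $m$.*

The measure $m$ is given in Eq. (27). In this section we derive an exact representation of the law of $A$. Section III estimates the influence of the past, and Section IV completes the proof. The symbols $\langle\cdot\rangle$ and Prob refer to the steady state with $x$ uniform.

### The frame of a characteristic

We first recall some standard bounds. Let $K\ge1$ bound the $C^9$ norm of the increments of $F$ on $[t-1,t]$. Comparison with a shortest segment on the torus gives $\int_{t-1}^t|\dot\gamma|^2\le CK^2$ for a minimizer. The variations $\pm(t'-t+1)h$ then give

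$$\psi(x+h,t)+\psi(x-h,t)-2\psi(x,t)\le CK^2|h|^2 .$$

By periodicity, $|\nabla\psi|\le CK^2$. The velocity of a minimizer is a supergradient of $\psi$, so it obeys the same bound.

For a characteristic $\gamma$, that is, a solution of $d\dot\gamma=\nabla F(\gamma,dt)$, put

$$\varphi_t(y)=\psi(\gamma(t)+y,t)-\psi(\gamma(t),t)-\dot\gamma(t)\cdot y,\qquad F^\gamma(y,dt)=F(\gamma(t)+y,dt).$$

From now on we write $F$ for $F^\gamma$. Fix an integer $r\le0$. The action of $\gamma+y$ on $[r,1]$ exceeds that of $\gamma$ by $\dot\gamma(1)\cdot y(1)+S(y)$, where

$$S(y)=\varphi_r(y(r))+\int_r^1\tfrac12|\dot y|^2dt+\int_r^1\big[F(y,dt)-F(0,dt)-y\cdot\nabla F(0,dt)\big].\tag{6}$$

Let $\mathcal X=\{y\in H^1[r,1]:y(1)=0\}$. Then $\gamma$ is a minimizer up to time 1 exactly on the event

$$\mathcal M=\{S\ge0\text{ on }\mathcal X\}.$$

With $H(t)=\nabla^2F(0,t)$, the second variation of $S$ is

$$Q(y)=y(r)\cdot\nabla^2\varphi_r(0)\,y(r)+\int_r^1|\dot y|^2dt+\int_r^1y\cdot dH\,y .\tag{7}$$

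Jacobi fields are the solutions of $d\dot z=dH\,z$. Let $J$ be the matrix solution with $J(r)=I$ and $\dot J(r)=\nabla^2\varphi_r(0)$. Put $A(t)=\dot JJ^{-1}$ and $D=\det J(1)$.

We use two ensembles. Under $\langle\cdot\rangle$, the curve $\gamma$ is the minimizer ending at a uniform point at time 1. Under $\mathbb E$, it is the characteristic leaving a uniform point $a$ at time $r$ with velocity $\nabla\psi(a,r)$.

In the second ensemble, the change of frame rotates each pair $(dB_k,dB'_k)$ by an adapted angle. By Lévy's characterization of Brownian motion, $F$ then has the law (2) and is independent of $\varphi_r$.

**Lemma 1.** *For every functional $\Phi\ge0$ of $\varphi_r$ and of the increments of $F$ on $[r,1]$,*

$$\langle\Phi\rangle=\mathbb E\,[\Phi\,1_{\mathcal M}\,D].\tag{8}$$

*In the first ensemble, almost surely, $A=A(1)$ and $A(t)=\nabla^2\varphi_t(0)$ at integer times $t\ge r$.*

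*Proof.* Let $\Omega$ be the set of positions at time $r$ of the minimizers that end at time 1. At each $a\in\Omega$, semiconcavity gives a paraboloid touching $\psi(\cdot,r)$ from above. Varying the initial point of the minimizer gives one touching from below. Their curvatures are bounded uniformly in $a$, so $\nabla\psi(\cdot,r)$ is Lipschitz on $\Omega$.

Hence $a\mapsto\gamma_a(1)$ is a Lipschitz map of $\Omega$ onto the torus. Its derivative is $J(1)$ almost everywhere. A point where $\psi(\cdot,1)$ is differentiable has exactly one preimage. On $\mathcal M$ we have $Q\ge0$ on $\mathcal X$, so by Jacobi's condition $J(t)$ is invertible for $t<1$, and $D\ge0$. The area formula gives (8).

Differentiating $\nabla\psi(\gamma_a(1),1)=\dot\gamma_a(1)$ at density points of $\Omega$ gives $AJ(1)=\dot J(1)$. This holds for every initial time. The matrices $J$ for different initial times therefore differ by constant right factors, which proves the last claim. ∎

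### Properties of the second variation

Suppose that $H$ oscillates by at most $K\ge1$ on a unit interval. Every Jacobi field then satisfies, on that interval,

$$\|\dot z\|_\infty\le CK\|z\|_\infty,\qquad\|z\|_{C^1}^2\le CK^3\int|z|^2.\tag{9}$$

The first bound follows by integrating $d\dot z=dH\,z$ by parts on intervals of length $1/(4K)$. It implies the second.

Let $\chi$ be a scalar Lipschitz function with $\chi(1)=0$, and let $z$ be a Jacobi field. If $\chi(r)=0$, or if $z=Jh$ for some vector $h$, integration by parts gives

$$Q(\chi z)=\int\dot\chi^2|z|^2.\tag{10}$$

By *adding* a function $G(y,t)$ to the potential we mean $F\to F+\int G\,dt$. Functions of $t$ alone drop out of $S$. If $G$ is a combination of forced modes with square-integrable coefficients, then under $\mathbb E$ we can write $F=F^\perp+\xi\int G\,dt$, where $\xi$ is a centered Gaussian variable independent of $F^\perp$.

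Our main choice is $G=1_{\hat I}(t)V(y)$, where $\hat I\subset[r,1]$ is an interval and

$$V(y)=\sum_i(1-\cos y_i)\ge0 .$$

Increasing $\xi$ by $\theta$ adds $\theta\int_{\hat I}V(y)$ to $S$ and $\theta\int_{\hat I}|y|^2$ to $Q$. Thus $1_{\mathcal M}$ is nondecreasing in $\xi$, and

$$\mu=\inf\Big\{Q(y):y\in\mathcal X,\ \int_{\hat I}|y|^2=1\Big\}$$

has the form $\xi-\xi_*$ when it is finite. Differentiating the Jacobi equation gives

$$J^T\partial_\xi\dot J-\dot J^T\partial_\xi J=\int_r^t1_{\hat I}\,J^TJ\,dt'.\tag{11}$$

Where $J$ is invertible, the left side equals $J^T(\partial_\xi A(t))J$.

If $Q$ is positive definite on $\mathcal X$, then $D>0$ and $Q(y)=\int|g|^2$, where $g=\dot y-A(t)y$ and $y(t)=-J(t)\int_t^1J^{-1}g$. Since $\ln D=\int\operatorname{Tr}A(t)\,dt$, Eq. (11) gives

$$\partial_\xi\ln D=\int_{\hat I}dt\int_t^1dt'\,\|J(t)J(t')^{-1}\|_{\rm HS}^2\ \ge\ \frac1\mu .\tag{12}$$

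Indeed, the double integral is the squared Hilbert–Schmidt norm of the map $g\mapsto1_{\hat I}\,y$, and $1/\mu$ is its squared operator norm. Consequently $D/\mu$ is nondecreasing in $\xi$.

## III. Estimates for the steady state

In this section $\gamma$ is the minimizer ending at a uniform point. For integers $j\le0$, let $I_j=[j,j+1]$ and $\hat I_j=[j-1,j+2]\cap(-\infty,1]$.

Let $K_j\ge1$ bound, on $\hat I_j$, the semiconcavity and Lipschitz constants of $\psi$ and the $C^8$ norm of the increments of $F$. Passing to the moving frame costs one derivative and one factor of the speed. The standard bounds above therefore give $\sup_j\langle K_j^p\rangle<\infty$ for every $p$.

### Nondegeneracy of the minimizer

Define

$$\mu_j=\inf_{y\in\mathcal X}\frac{Q(y)}{\int_{\hat I_j}|y|^2},\qquad\delta_j=\inf_{y\in\mathcal X}\frac{S(y)}{\int_{\hat I_j}V(y)},$$

omitting paths with zero denominator. Minimizing first over the earlier part of the path shows that these numbers do not depend on $r\le j-1$.

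**Lemma 2.** *We have $\sup_j\langle\mu_j^{-p}\rangle<\infty$ for $0<p<2$, and $\sup_j\langle\delta_j^{-p}\rangle<\infty$ for $0<p<1$.*

*Proof.* Take $\hat I=\hat I_j$ and fix $(\varphi_r,F^\perp)$. Let $\rho$ be the Gaussian density of $\xi$, and put $N(\xi)=1_{\mathcal M}D$. Let $R\ge1$ and $\tau=R\varepsilon\le1$. By (12), $N(\xi_*+\tau u)\le\tau N(\xi_*+u)$ for $u>0$. Starting from $|\xi|\le R$, a shift of size at most $1/R$ changes $\rho$ by a bounded factor. Hence

$$\int_{\xi_*}^{\xi_*+\varepsilon}N\rho\,1_{|\xi|\le R}\,d\xi\le C\tau^2\int_{\xi_*}^{\xi_*+1/R}N\rho\,d\xi .$$

Averaging and using (8), we obtain

$$\operatorname{Prob}(\mu_j\le\varepsilon)\le CR^2\varepsilon^2+\operatorname{Prob}(|\xi|>R).$$

The variable $\xi$ is a fixed linear combination of increments of Fourier coefficients over $\hat I_j$. So $|\xi|\le CK_j$, and all its moments are bounded. Taking for $R$ a small power of $1/\varepsilon$ proves the first claim.

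The quantity $\delta_j$ also has the form $\xi-\text{const}$, and $N$ is nondecreasing. The same argument, with $\tau$ in place of $\tau^2$, proves the second claim. ∎

Choose smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1=1$ on $I_j$ and $\chi_1=0$ outside $\hat I_j$. For $y\in\mathcal X$,

$$Q(\chi_1y)+Q(\chi_2y)=Q(y)+\int(\dot\chi_1^2+\dot\chi_2^2)|y|^2 .$$

Here $Q(\chi_2y)\ge0$, while $Q(\chi_1y)\ge\frac12\|\chi_1y\|^2_{H^1}-CK_j^2\int_{\hat I_j}|y|^2$. Therefore

$$\|y\|_{H^1(I_j)}^2\le g_jQ(y),\qquad g_j=2+CK_j^2/\mu_j,\qquad\sup_j\langle g_j^p\rangle<\infty\quad(0<p<2).\tag{13}$$

By Markov's inequality and the Borel–Cantelli lemma, almost surely there is a random $C$ such that

$$K_j,\ g_j,\ \delta_j^{-1}\le C(1+|j|)^2,\qquad\sum_{|j|\le L}g_j\le CL^{3/2}.\tag{14}$$

For the last bound it suffices to consider dyadic $L$.

### Decay of Jacobi fields

**Lemma 3.** *Let $z$ be a Jacobi field, and consider one of two cases:*

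*(i) $z=Jh$ and $\Sigma_k=I_{-k}$;*

*(ii) the time interval is $[-2L-1,1]$, and $\Sigma_k=I_{-k}\cup I_{-2L-1+k}$ for $0\le k\le L$.*

*Suppose that $\|y\|^2_{H^1(\Sigma_k)}\le G_kQ(y)$, with $G_k\ge1$, for all $y\in\mathcal X$ in case (i), and for all $y$ vanishing at both ends in case (ii). Then for $k\ge1$,*

$$\|z\|^2_{H^1(\Sigma_k)}\le G_k\exp\Big(-\frac12\sum_{l=1}^{k-1}\frac1{G_l}\Big)\int_{\Sigma_0}|z|^2.\tag{15}$$

*Proof.* Assume $z\ne0$. Put $u_l=\int_{\Sigma_l}|z|^2$ and $R_k=\sum_{l<k}1/u_l$. Let $\chi$ rise from 0 to 1 across $\Sigma_0,\dots,\Sigma_{k-1}$, with slope of size $1/(u_lR_k)$ on $\Sigma_l$, and let $\chi=1$ elsewhere. By (10), $Q(\chi z)=1/R_k$, so

$$u_k\le\|z\|^2_{H^1(\Sigma_k)}\le G_k/R_k .$$

It follows that $R_{k+1}\ge R_k(1+1/G_k)$. Iteration gives (15). ∎

In our applications $G_k$ is a bounded multiple of one or two of the $g_j$. By (14) and the Cauchy–Schwarz inequality, the sum in (15) for $k=L$ is then at least $c\sqrt L$.

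### A fourth-order bound

Let $M\ge1$ be the least number such that

$$\varphi_0(h)+\varphi_0(-h)\le h\cdot\nabla^2\varphi_0(0)h+M|h|^4\qquad\text{for all }h.\tag{16}$$

**Lemma 4.** *We have $\langle M^\alpha\rangle<\infty$ for $0<\alpha<2/3$. If $K$ is one plus the $C^8$ norm of the increments of $F$ on $[0,1]$, then $\langle e^{pK}\rangle<\infty$ for all $p$.*

*Proof.* Normalize $J(0)=I$, and let $\Lambda$ be the semiconcavity constant of $\varphi_0$. On $\mathcal M$, testing $Q\ge0$ on $(1-t)h$ gives $\|A(0)\|\le\Lambda+CK$. Gronwall's inequality for the pair $\big(z,(\dot z-(H-H(0))z)/K\big)$ gives $\|J\|\le(1+\Lambda)e^{CK}$ on $[0,1]$.

Under $\mathbb E$ with $r=0$, the variable $K$ has Gaussian tails, so $1_{\mathcal M}D$ is square integrable. By (8), both $e^K$ and $u=\int_0^1\|J\|^2$ have all moments under $\langle\cdot\rangle$.

To bound $\varphi_0(\pm h)$, use the trial paths $\pm y$ on $[r,0]$, where $y=Jh$. The odd terms cancel in the sum. The quadratic integrals equal $h\cdot A(0)h-y(r)\cdot A(r)y(r)$, and $\|A(r)\|\le CK_r$ as above. Taylor's formula gives

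$$\varphi_0(h)+\varphi_0(-h)\le h\cdot A(0)h+CK_r|y(r)|^2+C\sum_{r\le j<0}K_j\|y\|^4_{H^1(I_j)} .$$

By (14) and (15), the middle term vanishes as $r\to-\infty$. Hence

$$M\le1+Cu^2\sum_{k\ge1}K_{-k}\,g_{-k}^2\exp\Big(-\sum_{l=1}^{k-1}\frac1{g_{-l}}\Big).\tag{17}$$

Since $\alpha<2/3$, we can choose $1<p<2$ and $\beta$ with $2\alpha/p<\beta<p-2\alpha$. For dyadic $L$, put $\Gamma^p=L^{-1}\sum_{k<2L}g_{-k}^p$, so that $\langle\Gamma^p\rangle\le C$.

On the block $L\le k<2L$ we have $\sum g_{-k}^2\le L^{2/p}\Gamma^2$. The exponential in (17) is at most $Ce^{-cL/\Gamma}\le C(\Gamma/L)^\beta$ there. The $\alpha$th power of the block's contribution is thus at most

$$C\,u^{2\alpha}\big(\max_{k<2L}K_{-k}\big)^\alpha\,L^{2\alpha/p-\beta}\,\Gamma^{2\alpha+\beta}.$$

Every moment of the maximum grows more slowly than any power of $L$, and $2\alpha+\beta<p$. By Hölder's inequality the average of this expression is $O(L^{-c})$. We sum over dyadic $L$, using the subadditivity of $x^\alpha$. ∎

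Section IV requires some $\alpha>1/2$, which Lemma 4 provides.

### Taylor expansion at a typical point

**Lemma 5.** *Almost surely, $\varphi_1(h)=P(h)+o(|h|^4)$ for a polynomial $P$ of degree at most four.*

*Proof.* Fix a realization satisfying (14). We write "poly" for a bound $CL^{C}$, where $C$ does not depend on $L$, $h$ or the exponent $n$ below. Let $L$ be large and $|h|\le L^{-n}$, with $n$ a large fixed number. Let $y$ minimize $S$ subject to $y(1)=h$, with $r\le-2L-2$. Then $S(y)=\varphi_1(h)\le C|h|^2$.

*The path $y$ stays small.* Since $\gamma+y$ is a minimizer, $|\dot y|\le\text{poly}$ on $[-2L-1,1]$. The path $\tilde y=y-\max(t,0)h$ belongs to $\mathcal X$ and has $S(\tilde y)\le C|h|$. By the bound on $\delta_j$, we have $\int_{I_j}V(\tilde y)\le\text{poly}\,|h|$ for $j\ge-2L-1$. With the speed bound, this gives $\operatorname{dist}(\tilde y,2\pi\mathbb Z^d)\le\text{poly}\,|h|^{1/3}$. Since $\tilde y$ is continuous and $\tilde y(1)=0$, we get $|y|\le\text{poly}\,|h|^{1/3}$ on $[-2L-1,1]$.

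*The path $y$ decays.* It solves $d\dot y=dH'\,y$, where $dH'=\int_0^1\nabla^2F(\sigma y,dt)\,d\sigma$. On $I_j$ the oscillation of $H'-H$ is at most $CK_j\|y\|_{H^1(I_j)}\le\text{poly}$. By (9), therefore, $\|y\|_{C^1}\le\text{poly}\,|h|^{1/3}$, and the oscillation of $H'-H$ obeys the same bound.

For large $n$, Eq. (13) shows that the form $Q'$ built from $H'$ satisfies $Q'\ge Q/2$ on paths vanishing at both ends of $[-2L-1,1]$. Lemma 3(ii), applied to $Q'$, gives $\|y\|_{H^1(I_{-L})}\le e^{-c\sqrt L}$.

*Comparison with a smooth problem.* Restrict $S$ to paths that vanish for $t\le-L$. On the unit ball of $H^1$, its derivatives up to order six are bounded by poly. Its Hessian at zero is at least $1/\text{poly}$ on $\mathcal X$. By the implicit function theorem, its minimum over a ball of radius $1/\text{poly}$, subject to the end value $h$, is a function $\varphi^L(h)$ whose $C^5$ norm on $|h|\le L^{-n}$ is at most poly.

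Clearly $\varphi_1\le\varphi^L$. Conversely, cut $y$ off on $I_{-L}$. For large $n$ the resulting path lies in the ball. Since $\varphi_{-L}$ has Lipschitz constant at most poly, the cutoff changes the action by at most $\text{poly}\,e^{-c\sqrt L}$. Thus the fourth-order Taylor polynomial $P_L$ of $\varphi^L$ satisfies, with a smaller $c$,

$$|\varphi_1(h)-P_L(h)|\le e^{-c\sqrt L}+\text{poly}\,|h|^5,\qquad|h|\le L^{-n}.$$

Comparing $P_L$ and $P_{L+1}$ on the ball of radius $e^{-c\sqrt L/5}$ shows that their coefficients differ by at most $\text{poly}\,e^{-c\sqrt L/5}$. Hence $P_L$ converges to a polynomial $P$ with error $O(e^{-c'\sqrt L})$. The choice $L\approx|\ln|h||^3$ completes the proof. ∎

## IV. Asymptotics of the left tail

We now take $r=0$ and $\hat I=[0,1]$, and work under $\mathbb E$. Here $\varphi_0$ is the steady potential seen from a uniform point. By stationarity, it has the expansion of Lemma 5.

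### Reduction to two Gaussian variables

The infimum $\mu$ is now the lowest eigenvalue of $Q$ on $\mathcal X$ relative to the $L^2$ norm. We claim that it is almost surely simple.

By (3), the Hessians at zero of the forced cosines span all symmetric matrices. So for each symmetric matrix polynomial $B(t)$ with rational coefficients, the shift $dH\to dH+\theta B\,dt$ comes from adding forced modes. The function $\mu$ is concave in $\theta$, hence almost surely differentiable at $\theta=0$. The derivative equals $\int z\cdot Bz$ for every normalized eigenfunction $z$, so all of them have the same $z(t)\otimes z(t)$.

If $z$ and $z'$ were two orthonormal eigenfunctions, we would have $|z|=|z'|$ pointwise. Considering $(z\pm z')/\sqrt2$ would also give $z\otimes z'+z'\otimes z=0$. These two relations force $z=0$, which proves the claim.

Let $z$ be the eigenfunction with $\int|z|^2=1$, with a measurable choice of sign, and let $v=\dot z(1)\ne0$. The parts of $F$ that are even and odd in $y$ are independent. The objects $\xi_*$ and $z$ depend only on $\varphi_0$ and the even part of $F^\perp$.

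Given these, split off from the odd part its Gaussian coordinate $\eta$ along the function

$$\sum_iz_i(t)\,w(y_i),\qquad w(a)=2\sin a-\sin2a=2\sin a\,(1-\cos a)=a^3+O(a^5).$$

Let $\omega$ denote all the data other than $\xi$ and $\eta$. Given $\omega$, these two variables are independent centered Gaussians, with densities $\rho_1$ and $\rho_2$. By (3), their variances lie between two positive constants.

The coefficient of $\eta$ in $S$ is the odd functional $T(y)=\int\sum_iz_iw(y_i)\,dt$. It satisfies

$$|T(y)|\le2\|z\|_\infty\int V(y),\qquad T(az)=\ell a^3+O(a^5),\qquad\ell=\int\sum_iz_i^4\ge\frac1d .\tag{18}$$

Let $\mathcal C_\xi$ be the set of $\eta$ for which $\mathcal M$ holds, and put $q(\xi)=\int_{\mathcal C_\xi}\rho_2$. Since $S$ is affine in $\eta$, the set $\mathcal C_\xi$ is a closed interval. It increases with $\xi$ and is empty for $\xi<\xi_*$.

Below, $\kappa$ denotes $e^{CK}$, with $C$ changing from line to line. Here $K$ is the norm from Lemma 4, computed for the even part of $F$. Bounded shifts of $\xi$ change $K$ by bounded amounts.

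For $\xi>\xi_*$, put $Z=J(t)J(1)^{-1}$. Then (11) and (9) give the matrix inequality

$$\partial_\xi A=\int_0^1Z^TZ\,dt\ \ge\ \frac{I+A^2}{\kappa}.\tag{19}$$

Let $Y(\xi)$ stand for $\operatorname{Tr}\Pi A$ or for $\lambda_1$. In both cases $Y$ is locally Lipschitz and $Y'\ge(1+Y^2)/\kappa$, where for $\lambda_1$ we take the right derivative. By (8), $Y$ has a density, whose value at $-s$ is

$$\mathbb E f_s(\omega),\qquad f_s=\frac{\rho_1\,D\,q}{Y'}\bigg|_{\xi=\xi_s},\qquad Y(\xi_s)=-s.\tag{20}$$

We set $f_s=0$ if the level $-s$ is not attained. It remains to dominate $s^{7/2}f_s$ and to find its limit.

### The uniform bound

Let $s\ge1$ and $\mu=\xi_s-\xi_*$. For $\xi_*<\xi\le\xi_s$ we have $\lambda_1\le-s$, and $(-1/\lambda_1)'\ge1/\kappa$ by (19). Integration gives

$$\min(\mu,1)\le\kappa/s.\tag{21}$$

Suppose that $\mu\le1$, so that $\|z\|_{C^1}\le\kappa$ by (9). Let $\eta_1<\eta_2$ lie in $\mathcal C_{\xi_s}$. Add the inequality $S(az)\ge0$ at $\eta_1$ to the inequality $S(-az)\ge0$ at $\eta_2$. Using (16) and $Q(z)=\mu$, we obtain

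$$(\eta_2-\eta_1)\,T(az)\le\mu a^2+\kappa Ma^4 .$$

For $0<a\le1/\|z\|_\infty$ we have $T(az)\ge ca^3$. The choice $a=\sqrt{\mu/M}/\|z\|_\infty$ gives

$$|\mathcal C_{\xi_s}|\le\kappa\sqrt{M\mu}.\tag{22}$$

The same bound holds at every $\xi=\xi_*+\mu$ with $0<\mu\le1$.

Now let $\xi\in[\xi_s+1,\xi_s+2]$. By (18), $\mathcal C_\xi$ contains the $1/\kappa$-neighborhood of $\mathcal C_{\xi_s}$. This neighborhood contains an interval of length $1/\kappa$ on which $\rho_2\ge c\max_{\mathcal C_{\xi_s}}\rho_2$: move from the maximum point toward the origin. Therefore $q(\xi_s)\le\kappa\sqrt{M\mu}\,q(\xi)$.

By (12), $D(\xi_s)\le\mu D(\xi)$. Combining the two bounds gives

$$(Dq)(\xi_s)\le\kappa\,M^{1/2}\min(\mu,1)^{3/2}\,(Dq)(\xi).$$

This also holds for $\mu>1$, because $Dq$ is nondecreasing. Finally, $\rho_1(\xi_s)\le\kappa\rho_1(\xi)$ and $1/Y'(\xi_s)\le\kappa/s^2$. Using (21) and integrating over $\xi$, we find

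$$\sup_{s\ge1}s^{7/2}f_s\le M^{1/2}\int\kappa\,\rho_1Dq\,d\xi.\tag{23}$$

By (8), the expectation of the right side is $\langle\kappa M^{1/2}\rangle$. This is finite by Lemma 4 and Hölder's inequality.

### The width of the interval $\mathcal C_\xi$

Let $\eta_*$ be the unique value of $\eta$ for which the cubic term of $a\mapsto S(az)$ vanishes. Let $S_*$ be the action at $(\xi_*,\eta_*)$. By Lemma 5, it has an expansion in the $H^1$ norm,

$$S_*=\tfrac12Q_*+S_3+S_4+o(\|y\|^4).$$

Write $y=az+y^\perp$, with $y^\perp$ orthogonal to $z$ in $L^2$. The form $Q_*$ is coercive on such $y^\perp$. Hence the part of $S_3(y)$ linear in $y^\perp$ equals $-a^2Q_*(y_0,y^\perp)$ for a unique $y_0\perp z$. Put $\zeta=S_4(z)-\frac12Q_*(y_0)$ and $\eta'=\eta-\eta_*$. As $(y,\mu,\eta')\to0$,

$$S=\tfrac12\mu a^2+\ell\eta'a^3+\zeta a^4+\tfrac12Q_*(y^\perp-a^2y_0)+o\big(a^4+\|y^\perp\|^2\big).\tag{24}$$

In particular, $S_*\ge0$ implies $\zeta\ge0$. Call $\omega$ *strict* if $\zeta>0$ and $S_*(y)>0$ for all nonzero $y\in\mathcal X$.

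Almost surely, $S_*\ge0$ implies strictness. To see this, add $\theta U$ to the potential, where $U(y)=\sum_i(1-\cos y_i)^2$. This is allowed by (3). It leaves $H$, $z$ and $\eta_*$ unchanged, adds $\theta\int U(y)$ to $S_*$, and adds $\theta\ell/4$ to $\zeta$. Also, $\int U(y)>0$ for nonzero $y\in\mathcal X$. So on each line in this direction there is at most one $\theta$ for which $S_*\ge0$ holds without strictness.

We also need a compactness property. The functional $S_*-\frac12\int|\dot y|^2$ is weakly sequentially continuous and is bounded below by $-C(1+\|y\|)$. Hence every sequence with $\limsup S_*(y_n)\le0$ has a subsequence converging uniformly to some $y$ with $S_*(y)\le0$. If $y=0$, the convergence holds in $H^1$.

Suppose that $\mathcal C_\xi$ is nonempty for all $\xi>\xi_*$. By (22), these nested compact intervals shrink to a point as $\xi\downarrow\xi_*$. At that point $S\ge0$ for $\xi=\xi_*$, so the cubic term vanishes and the point is $\eta_*$. Thus $S_*\ge0$. It follows that for almost every non-strict $\omega$, the function $q$ vanishes near $\xi_*$.

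For strict $\omega$, compactness shows that $S_*$ is bounded away from zero outside any ball about the origin. Moreover, $|S-S_*|\le C(\mu+|\eta'|)$ uniformly in $y$. For small $(\mu,\eta')$, the event $\mathcal M$ is therefore decided in an arbitrarily small ball.

Fix $\varepsilon>0$. In a small enough ball, (24) bounds $S$ from below by $\frac12\mu a^2+\ell\eta'a^3+(\zeta-\varepsilon)a^4$. At $y^\perp=a^2y_0$, it bounds $S$ from above by the same polynomial with $\zeta+\varepsilon$. So the condition $(\ell\eta')^2\le2\mu(\zeta-\varepsilon)$ is sufficient for $\mathcal M$. Testing at $a=-\ell\eta'/(2\zeta+2\varepsilon)$ shows that $(\ell\eta')^2\le2\mu(\zeta+\varepsilon)$ is necessary. Consequently

$$q(\xi_*+\mu)\sim\rho_2(\eta_*)\,\frac{2\sqrt{2\zeta\mu}}{\ell},\qquad\mu\downarrow0 .\tag{25}$$

### The limit

The matrices $J(1)$ and $\dot J(1)$ are analytic in $\xi$. At $\xi_*$ the kernel of $J(1)$ is spanned by $z(0)$, and $\dot J(1)z(0)=v$. Since $J^T\dot J$ is symmetric, $v$ spans the kernel of $J(1)^T$. Equation (11) gives $v\cdot\partial_\xi J(1)\,z(0)=-1$.

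Hence $D$ has a simple zero at $\xi_*$, with $D'(\xi_*)>0$, and

$$A=-\frac{v\otimes v}{\mu}+A_{\rm reg}(\mu),\tag{26}$$

where $A_{\rm reg}$ is analytic at zero.

Put $\beta=v\cdot\Pi v$ if $Y=\operatorname{Tr}\Pi A$, and $\beta=|v|^2$ if $Y=\lambda_1$. In both cases $Y+\beta/\mu$ is analytic at zero. If $\beta=0$, then $f_s=0$ for large $s$. Otherwise $\mu\sim\beta/s$ and $Y'\sim s^2/\beta$. Inserting these relations and (25) into (20) gives, almost surely,

$$s^{7/2}f_s\to\Theta\,\beta^{5/2},\qquad\Theta=1_{\rm strict}\,\frac{2\sqrt{2\zeta}}{\ell}\,D'(\xi_*)\,\rho_1(\xi_*)\,\rho_2(\eta_*).$$

By (23) we may take expectations. This proves the limits in the theorem, with the finite measure

$$m(de)=\mathbb E\big[\Theta\,|v|^5;\ \pm v/|v|\in de\big].\tag{27}$$

By (26), as $\mu\downarrow0$ the direction $\pm e$ tends to $\pm v/|v|$. The eigenvalues $\lambda_2,\dots,\lambda_d$ tend to those of the form $A_{\rm reg}(0)$ restricted to $v^\perp$. Inserting a bounded continuous function of these variables into (20) proves the convergence in law in part (b).

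### Positivity of the prefactor

Fix $\varphi_0$ and a unit vector $\mathbf n$. Choose a smooth symmetric path $A(t)$ on $[0,1)$ that starts at $\nabla^2\varphi_0(0)$ and equals $-\mathbf n\otimes\mathbf n/(1-t)$ near $t=1$. Then $\dot H=\dot A+A^2$ vanishes near $t=1$, so it defines a smooth $H$ on $[0,1]$.

For this $H$, the first conjugate time is $t=1$. The lowest eigenvalue of $Q$ is zero and simple, and $v$ is parallel to $\mathbf n$. Near a simple eigenvalue, $\pm v$ depends continuously on $H$ in the uniform norm. By (3), the Brownian motion $H$ has full support. So $\pm v/|v|$ lies in any given neighborhood of $\pm\mathbf n$ with positive probability.

This event is unchanged by adding $\theta U$. It therefore suffices to show that strictness holds for all large $\theta$. First increase $\theta$ until $\zeta>0$. By (24), $S_*$ is then positive on a punctured ball about the origin.

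Suppose that $S_*(y_n)+\theta_n\int U(y_n)\le0$, with $y_n\neq0$ and $\theta_n\to\infty$. Since $S_*$ is bounded below, $\int U(y_n)\to0$. By compactness, a subsequence tends to zero in $H^1$, which contradicts positivity on the punctured ball.

Thus $m$ has full support, and the integral in (5) is positive. The theorem is proved. ∎

## V. Concluding remarks

As $y\to0$, the ratio $\mathbf n\cdot[\mathbf u(x+y\mathbf n)-\mathbf u(x)]/y$ converges in law to $\mathbf n\cdot A\mathbf n$. The scaling function of the longitudinal velocity-difference PDF, denoted $w(z)$ in [2], is therefore $p_\Pi$ with $\Pi=\mathbf n\otimes\mathbf n$. By (5),

$$w(z)\sim|z|^{-7/2}\int|\mathbf n\cdot e|^5\,m(de),\qquad z\to-\infty .$$

The exponent $7/2$ replaces the values $3,6,10$ proposed in [2] for $d=1,2,3$. The choice $\Pi=I/d$ shows that $\nabla\cdot\mathbf u$ has the same tail as $\lambda_1$, including the prefactor. Since the positive part of $\lambda_d$ has all moments, $\langle\|A\|^p\rangle$ with $p>0$ is finite exactly when $p<5/2$.

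The theorem also rules out the closure itself. In weak form, the closed equation of [2] reads

$$\big\langle\chi\operatorname{Tr}A-\operatorname{Tr}(A^2\nabla\chi)+\mathcal L\chi+a\chi\big\rangle=0,\tag{28}$$

where $\chi(A)$ is a test function, $\mathcal L$ is a second-order operator with constant coefficients, and $a$ is the anomaly.

By part (b) and the moment bounds on the positive part of $\lambda_d$, every continuous $\chi$ with compact support away from zero satisfies

$$s^{5/2}\langle\chi(A/s)\rangle\to\int m(de)\int_0^\infty\chi(-\tau\,e\otimes e)\,\tau^{-7/2}d\tau .$$

Use a smooth test function of this kind, $\chi(A/s)$, in (28), and multiply by $s^{3/2}$. The last two terms tend to zero. After an integration by parts in $\tau$, the first two tend to

$$\frac12\int m(de)\int_0^\infty\chi(-\tau\,e\otimes e)\,\tau^{-5/2}d\tau ,$$

which is positive for a suitable $\chi\ge0$. Thus (28) fails for every constant $a$ and in every dimension.

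Our result concerns the inviscid steady state, so the limit $\nu\to0$ precedes the limit of small separation. We have not studied the gradient PDF at small positive viscosity, the precise form of the right tail, or forces that violate (3). The exponent does not depend on the force, while the measure $m$ does.
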